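\documentclass[oneside,english]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}

\begin{document}
\title{Symmetry and Stability of the Baby Skyrmion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For more than thirty years the soliton of the planar Skyrme model has been computed from a rotationally symmetric ansatz, the hedgehog. We prove that, up to rigid motions, the hedgehog is the only minimizer of the energy among all maps of degree one. This holds for every value of the couplings and for a class of potentials containing the standard ones. We also prove stability estimates with the optimal exponent.
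\end{abstract}

\maketitle

\section{Introduction}

\noindent To describe the nucleon as a soliton, Skyrme \cite{Sk} introduced an energy for sphere-valued maps and studied it on a symmetric configuration, now called the hedgehog. His energy has a planar counterpart, the baby Skyrme model \cite{BB},\cite{LPZ},\cite{PSZ}. Its basic soliton is likewise taken to be a hedgehog, and numerical work supports this choice \cite{PSZ},\cite{We},\cite{HK}. But whether the hedgehog has the least energy among \textit{all} maps of degree one has, to our knowledge, remained open outside the explicitly solvable cases. Symmetrization acts on real functions, and it forgets the phase that carries the degree.

The same difficulty arises with a magnetic field. Erd\H{o}s \cite{Er} overcame it in his proof of the magnetic isoperimetric inequality: Stokes' theorem fixes the circulation of the phase around each level set, and this is enough to rearrange. The rearrangement lands on the wrong radial problem, and a separate comparison lemma leads back to the right one. Ghanta, Junge and Morin \cite{GJM} kept track of the remainders in both steps and obtained a stability estimate.

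We carry their scheme over to the baby Skyrme model, with the degree in the role of the magnetic flux. We find that a minimizer exists, that it is a hedgehog, and that it is unique up to rigid motions. No parameter has to be small or large. We then show that a map with nearly the least energy is close to a hedgehog.

Lin and Yang \cite{LY} and Li and Zhu \cite{LZ} proved that minimizers of degree one exist for a particular potential and a range of couplings. Their compactness arguments do not determine the shape. Woodward \cite{Wo} describes the minimizers of a regularized model in a limit where they concentrate. Very recently, symmetry and uniqueness were proved for the skyrmions of chiral magnets in several ranges of parameters \cite{Du},\cite{DMSS},\cite{Li}. Those solitons are stabilized by a term linear in the gradient instead of Skyrme's quartic term, so these results do not cover our problem.

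\section{Statement of Problem and Main Result}

\noindent For a map $m:\mathbb{R}^{2}\rightarrow\mathbb{S}^{2}$ we write
\[
u:=1-m_{3}\in[0,2],\qquad b:=-m\cdot(\partial_{1}m\times\partial_{2}m),\qquad\Omega_{t}:=\{u>t\}.
\]
The baby Skyrme energy with coupling $\kappa>0$ and potential $V$ is
\begin{equation}
E(m):=\int_{\mathbb{R}^{2}}\Big(\frac{1}{2}|\nabla m|^{2}+\frac{\kappa^{2}}{2}b^{2}+V(u)\Big)dx.\label{eq:E}
\end{equation}
Note that $b^{2}=|\partial_{1}m\times\partial_{2}m|^{2}$. Throughout we assume that $V\in C([0,2])\cap C^{1}((0,2))$, that $V(0)=0$, and that
\begin{equation}
V(t)>0\quad\text{and}\quad tV'(t)\leq4V(t)\qquad\text{for }0<t<2.\label{eq:V}
\end{equation}
This covers the ``old'' potential $t$ of \cite{PSZ}, the ``new'' or easy-axis potential $t(2-t)$ of \cite{BB},\cite{We}, the family $t^{\gamma}$ with $0<\gamma\leq4$ of \cite{HK}, and all their positive linear combinations.

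Let $\mathcal{M}$ be the set of $m\in H_{\mathrm{loc}}^{1}(\mathbb{R}^{2};\mathbb{S}^{2})$ such that
\[
E(m)<\infty,\qquad|\Omega_{t}|<\infty\ \text{ for all }t>0,\qquad\frac{1}{4\pi}\int_{\mathbb{R}^{2}}b\,dx=1.
\]
The second condition selects the vacuum $e_{3}$ at infinity, and is automatic if $V(2)>0$. The third says that $m$ has degree one. The opposite degree is obtained by a reflection. For $0<R\leq\infty$ we set $\mathcal{M}_{R}:=\{m\in\mathcal{M}:|\Omega_{0}|\leq\pi R^{2}\}$, so that $\mathcal{M}_{\infty}=\mathcal{M}$. We identify $\mathbb{R}^{2}$ with $\mathbb{C}$ and denote by $D_{r}$ the disk of radius $r$ centered at the origin. A rigid motion is a map $g(z)=e^{i\tau}z+z_{0}$.

\begin{defn*}
A hedgehog is a map of the form
\[
h(re^{i\vartheta})=\big(e^{i\vartheta}\sin f(r),\,\cos f(r)\big),
\]
where $f$ is continuous and nonincreasing, $f(0)=\pi$ and $f(\infty)=0$.
\end{defn*}

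\begin{defn*}
The Fraenkel asymmetry of a set $U$ of area $\pi r^{2}$ is
\[
\mathcal{A}(U):=\inf_{x_{0}\in\mathbb{R}^{2}}\frac{|U\triangle(x_{0}+D_{r})|}{2|U|}\leq1.
\]
\end{defn*}

Our main result identifies the minimizer.

\begin{thm}
\label{thm:main}Let $\kappa>0$ and $0<R\leq\infty$. There is a hedgehog $h\in\mathcal{M}_{R}$ such that
\begin{equation}
E(m)\geq E(h)\qquad\text{for all }m\in\mathcal{M}_{R},\label{eq:main}
\end{equation}
with equality if and only if $m=h\circ g$ for a rigid motion $g$.
\end{thm}

\begin{rem}
The case $R=\infty$ is the question raised in the introduction. The case $R<\infty$ is a Faber-Krahn inequality: among all domains of given area, a Skyrmion confined by the boundary condition $m=e_{3}$ has the least energy on the disk.
\end{rem}

We can also add a remainder term to (\ref{eq:main}).

\begin{thm}
\label{thm:stab}Let $R=\infty$, and assume $tV'(t)<4V(t)$ on $(0,2)$. For each $t\in(0,2)$ there is $c=c(\kappa,V,t)>0$ such that for all $m\in\mathcal{M}$
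\begin{equation}
E(m)\geq E(h)+c\,\mathcal{A}(\Omega_{t})^{2}.\label{eq:asym}
\end{equation}
If in addition $V\in C^{2}([0,2])$ and $V'(0)>0$, then there is $c=c(\kappa,V)>0$ such that
\begin{equation}
E(m)\geq E(h)+c\,\inf_{g}\int_{\mathbb{R}^{2}}|\nabla(m-h\circ g)|^{2}dx,\label{eq:H1}
\end{equation}
where the infimum is over rigid motions.
\end{thm}

\begin{rem}
Both estimates apply to the old and to the new potential, and both exponents are optimal. Take $m(x)=h(\ell x_{1},x_{2}/\ell)$ with $\ell$ near $1$. Only the first term of (\ref{eq:E}) changes, by the factor $\frac{1}{2}(\ell^{2}+\ell^{-2})$, so $E(m)-E(h)$ is of order $(\ell-1)^{2}$. The sets $\Omega_{t}$ are ellipses with asymmetry of order $|\ell-1|$. The quantity $\int(|\partial_{1}m|^{2}-|\partial_{2}m|^{2})dx$, which vanishes for every $h\circ g$, is also of order $|\ell-1|$.
\end{rem}

When $V$ is a multiple of $t^{4}$, the borderline case of (\ref{eq:V}), a harmonic map of the right size is an explicit solution \cite{LPZ}. It attains a topological lower bound and is therefore known to be a minimizer. For the standard potentials that bound is not attained and the profile is not explicit. The estimate (\ref{eq:H1}) is a counterpart of the stability theorem for harmonic maps of degree one in \cite{BMS}. We make no claim about higher degrees, about potentials violating (\ref{eq:V}), or about Skyrme's model in three dimensions.

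We begin with a rearrangement inequality. See Proposition \ref{prop:rearr}. Following \cite{Er} and \cite{GJM}, we separate the phase of $m$ and compute its circulation around $\Omega_{t}$. We then apply to $\Omega_{t}$ the \textit{quantitative isoperimetric inequality} of Fusco, Maggi and Pratelli \cite{FMP}.

\begin{thm}
\label{thm:iso}There is a universal constant $c_{0}>0$ such that every set $U\subset\mathbb{R}^{2}$ with $0<|U|<\infty$ and finite perimeter $\mathcal{P}(U)$ satisfies
\[
\mathcal{P}(U)^{2}\geq4\pi|U|\big(1+c_{0}\mathcal{A}(U)^{2}\big).
\]
\end{thm}

\noindent The isoperimetric inequality has also been used to prove symmetry in nonlinear elasticity \cite{SS} and for maps with prescribed Jacobian \cite{GKL}. There it is applied in the target, to the images of concentric spheres.

As in the magnetic problem, the rearrangement produces the wrong radial functional. The Dirichlet energy of a hedgehog is
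\[
4\pi+\pi\int_{0}^{\infty}\Big(|f'|-\frac{\sin f}{r}\Big)^{2}r\,dr,
\]
and our lower bound contains only the positive part of the expression in parentheses. Two new observations close the gap. The smaller functional is strictly convex along geometric means of the area densities of the level sets, so it has a unique minimizer. See Lemma \ref{lem:convex}. And under (\ref{eq:V}), this minimizer satisfies $|f'|\geq\sin f/r$, so nothing has been lost. This is our \textit{comparison lemma}, Lemma \ref{lem:compare}.

In the second part of the paper we turn the remainders, which are integrals over the levels, into the estimates of Theorem \ref{thm:stab}.

\part{The Minimality of the Hedgehog}

\noindent Here we prove Theorem \ref{thm:main}. The inequality (\ref{eq:main}), with a remainder involving the asymmetry of the level sets, is Corollary \ref{cor:goal}.

\section{The Topological Rearrangement Inequality}

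\noindent Let $m\in\mathcal{M}_{R}$ and $s(t):=\sqrt{t(2-t)}$. On $\{0<u<2\}$ the gradient of the phase of $m_{1}+im_{2}$ is $w:=s(u)^{-2}(m_{1}\nabla m_{2}-m_{2}\nabla m_{1})$. With $w^{\perp}:=(-w_{2},w_{1})$ we put
\[
\xi:=s(u)^{-1}\nabla u,\qquad\eta:=s(u)\,w^{\perp}.
\]
Spherical coordinates on the target give
\begin{equation}
|\nabla m|^{2}=|\xi|^{2}+|\eta|^{2},\qquad b=\xi\cdot\eta.\label{eq:polar}
\end{equation}
On $\{u=0\}\cup\{u=2\}$ we have $\nabla m=0$ almost everywhere. Hence $b$ vanishes almost everywhere outside $G:=\{\nabla u\neq0\}$.

Let $\Gamma_{t}$ be the reduced boundary of $\Omega_{t}$. For almost every $t\in(0,2)$ its length is $\mathcal{P}(\Omega_{t})<\infty$, and $u=t$ and $\nabla u\neq0$ at $\mathcal{H}^{1}$-almost every point of it. The coarea formula \cite[Theorem 3.40]{AFP} reads
\begin{equation}
\int_{G}F\,dx=2\pi\int_{0}^{2}\langle F\rangle_{t}\,dt,\qquad\langle F\rangle_{t}:=\frac{1}{2\pi}\int_{\Gamma_{t}}\frac{F}{|\nabla u|}\,d\mathcal{H}^{1},\label{eq:coarea}
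\end{equation}
for Borel functions $F$ that are nonnegative or integrable. We attach two numbers to each level:
\[
a(t):=\langle1\rangle_{t},\qquad k(t):=\langle|\xi|^{2}\rangle_{t}.
\]

For any measurable $a:(0,2)\rightarrow(0,\infty)$ define
\[
\rho_{a}(t):=\Big(2\int_{t}^{2}a\Big)^{1/2},\qquad k_{a}:=\frac{\rho_{a}^{2}}{s^{2}a}.
\]
For a hedgehog with $f'<0$, the set $\Omega_{t}$ is the disk of radius $\rho_{a}(t)$, and $k=k_{a}$. Let $\mathcal{D}_{R}$ be the set of those $a$ with $\rho_{a}(t)<\infty$ for $t>0$ and $\rho_{a}(0)\leq R$. Our radial functional is
\[
\mathcal{F}(a):=\int_{0}^{2}\Big(\Psi(k_{a})+\frac{\kappa^{2}}{2a}+Va\Big)dt,\qquad\Psi(k):=\begin{cases}
\frac{1}{2}(k+k^{-1}), & k\geq1,\\
1, & k\leq1.
\end{cases}
\]

\begin{prop}
\label{prop:rearr}Let $m\in\mathcal{M}_{R}$. Then $a\in\mathcal{D}_{R}$, $0<k<\infty$ almost everywhere, and
\begin{equation}
E(m)=2\pi\int_{0}^{2}\Big(\frac{k+k^{-1}}{2}+\frac{\kappa^{2}}{2a}+Va\Big)dt+\mathcal{R}(m),\label{eq:identity}
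\end{equation}
where
\[
\mathcal{R}(m):=\frac{1}{2}\int_{G}\Big(\Big|\eta-\frac{\xi}{k(u)}\Big|^{2}+\kappa^{2}\Big(b-\frac{1}{a(u)}\Big)^{2}\Big)dx+\int_{\mathbb{R}^{2}\setminus G}\Big(\frac{|\nabla m|^{2}}{2}+V(u)\Big)dx.
\]
For almost every $t$,
\begin{equation}
\pi s^{2}ak_{a}\leq|\Omega_{t}|\leq|\Omega_{t}|\big(1+c_{0}\mathcal{A}(\Omega_{t})^{2}\big)\leq\pi s^{2}ak.\label{eq:chain}
\end{equation}
In particular $k\geq k_{a}$, and $E(m)\geq2\pi\mathcal{F}(a)$.
\end{prop}

\subsection{The Proof of Proposition \ref{prop:rearr}}

Since $b=\nabla u\cdot w^{\perp}$, the number $2\pi\langle b\rangle_{t}$ is the circulation of $w$ around $\Omega_{t}$. It is fixed by the degree.

\begin{lem}
\label{lem:stokes}For almost every $t\in(0,2)$ we have $\langle b\rangle_{t}=1$.
\end{lem}

\begin{proof}
Let $\chi\in C^{\infty}([0,2])$ have mean value $\bar{\chi}$. The function $n\mapsto\chi(1-n_{3})-\bar{\chi}$ has mean zero on $\mathbb{S}^{2}$, so its product with the area form is exact. If $m$ is smooth on the Riemann sphere $\mathbb{R}^{2}\cup\{\infty\}$, Stokes' theorem gives
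\begin{equation}
\int\chi(u)\,b\,dx=\bar{\chi}\int b\,dx.\label{eq:stokes}
\end{equation}
By conformal invariance, and because a point has zero capacity, every $m\in\mathcal{M}$ is an $H^{1}$ map on the Riemann sphere. Smooth maps are dense in $H^{1}(\mathbb{S}^{2};\mathbb{S}^{2})$ \cite[Section 4]{SU}. Along a suitable approximating sequence $b$ converges in $L^{1}$, and $\chi(u)$ converges boundedly almost everywhere. So (\ref{eq:stokes}) holds for $m$. By (\ref{eq:coarea}) it says that $\int_{0}^{2}\chi\langle b\rangle_{t}\,dt=\int_{0}^{2}\chi\,dt$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rearr}]
By (\ref{eq:coarea}), $k$ is integrable and
\[
\pi\rho_{a}(t)^{2}=|\Omega_{t}\cap G|\leq|\Omega_{t}|\qquad\text{for }0\leq t<2.
\]
By Lemma \ref{lem:stokes}, almost every $\Gamma_{t}$ has positive length, so $a$ and $k$ are positive. This shows $a\in\mathcal{D}_{R}$ and the first inequality in (\ref{eq:chain}).

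Expanding the squares and using $\langle\xi\cdot\eta\rangle_{t}=\langle b\rangle_{t}=1$, we get
\begin{equation}
\langle|\eta|^{2}\rangle_{t}=\frac{1}{k}+\Big\langle\Big|\eta-\frac{\xi}{k}\Big|^{2}\Big\rangle_{t},\qquad\langle b^{2}\rangle_{t}=\frac{1}{a}+\Big\langle\Big(b-\frac{1}{a}\Big)^{2}\Big\rangle_{t}.\label{eq:squares}
\end{equation}
Together with (\ref{eq:polar}) and (\ref{eq:coarea}) this gives (\ref{eq:identity}). By the Cauchy-Schwarz inequality,
\[
\mathcal{P}(\Omega_{t})^{2}=4\pi^{2}s^{2}\langle|\xi|\rangle_{t}^{2}\leq4\pi^{2}s^{2}ak,
\]
and Theorem \ref{thm:iso} gives the last inequality in (\ref{eq:chain}). Finally $\frac{1}{2}(k+k^{-1})\geq\Psi(k)\geq\Psi(k_{a})$, because $\Psi$ is nondecreasing.
\end{proof}

\section{The Comparison Lemma}

\noindent In this section we show that the minimum of $2\pi\mathcal{F}$ is the energy of a hedgehog. First we find the minimizer. The interpolation we use is the one familiar from geometric programming \cite{DPZ}.

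\begin{lem}
\label{lem:convex}If $a_{1},a_{2}\in\mathcal{D}_{R}$, then $\bar{a}:=\sqrt{a_{1}a_{2}}\in\mathcal{D}_{R}$ and
\begin{equation}
k_{\bar{a}}\leq\sqrt{k_{a_{1}}k_{a_{2}}}.\label{eq:geom}
\end{equation}
The functional $\mathcal{F}$ has a unique minimizer $a_{0}$ in $\mathcal{D}_{R}$, and $\mathcal{F}(a_{0})<\infty$.
\end{lem}

\begin{proof}
The Cauchy-Schwarz inequality gives $\rho_{\bar{a}}^{2}\leq\rho_{a_{1}}\rho_{a_{2}}$, which proves the first statement. The function $x\mapsto\Psi(e^{x})=\cosh(x_{+})$ is convex and nondecreasing, so $2\Psi(k_{\bar{a}})\leq\Psi(k_{a_{1}})+\Psi(k_{a_{2}})$. Therefore
\begin{equation}
\mathcal{F}(a_{1})+\mathcal{F}(a_{2})\geq2\mathcal{F}(\bar{a})+\int_{0}^{2}\Big(\frac{\kappa^{2}}{2}\big(a_{1}^{-\frac{1}{2}}-a_{2}^{-\frac{1}{2}}\big)^{2}+V\big(a_{1}^{\frac{1}{2}}-a_{2}^{\frac{1}{2}}\big)^{2}\Big)dt.\label{eq:convex}
\end{equation}
The infimum of $\mathcal{F}$ is finite: for small $\varepsilon>0$ the function $a=\varepsilon t^{-1/2}$ lies in $\mathcal{D}_{R}$ and has $k_{a}\leq4t^{-1/2}$.

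Let $(a_{n})$ be a minimizing sequence. By (\ref{eq:convex}), $a_{n}^{-1/2}$ and $(Va_{n})^{1/2}$ are Cauchy sequences in $L^{2}$. So a subsequence of $a_{n}$ converges almost everywhere to a function $a_{0}$ with values in $(0,\infty)$. Fatou's lemma gives $\rho_{a_{0}}\leq\liminf\rho_{a_{n}}$, and then $\mathcal{F}(a_{0})\leq\inf\mathcal{F}$, with the convention $\Psi(\infty)=\infty$. In particular $\rho_{a_{0}}$ is finite on $(0,2)$, so $a_{0}\in\mathcal{D}_{R}$. Uniqueness follows from (\ref{eq:convex}).
\end{proof}

We write $\rho_{0}:=\rho_{a_{0}}$, $k_{0}:=k_{a_{0}}$ and $R_{0}:=\rho_{0}(0)\leq R$. The next lemma is the only place where the inequality $tV'\leq4V$ is used.

\begin{lem}
\label{lem:compare}The minimizer $a_{0}$ is positive and of class $C^{1}$ on $(0,2)$, and $k_{0}\geq1$. If $tV'<4V$ on $(0,2)$, then $k_{0}>1$ on $(0,2)$.
\end{lem}

\begin{proof}
Put $\mu:=k_{0}\Psi'(k_{0})=\frac{1}{2}(k_{0}-k_{0}^{-1})_{+}$. Since $k_{0}\leq2\Psi(k_{0})$, both $k_{0}$ and $\mu$ are integrable. For a bounded function $\zeta$ and small $\varepsilon$, let $a_{\varepsilon}:=a_{0}(1+\varepsilon\zeta)$. Then
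\[
k_{a_{\varepsilon}}=k_{0}\frac{1+\varepsilon\bar{\zeta}}{1+\varepsilon\zeta},\qquad\bar{\zeta}(t):=\frac{2}{\rho_{0}(t)^{2}}\int_{t}^{2}a_{0}\zeta,
\]
and $\bar{\zeta}$ is bounded. Dominated convergence and Fubini's theorem give
\[
\frac{d}{d\varepsilon}\mathcal{F}(a_{\varepsilon})\Big|_{\varepsilon=0}=\int_{0}^{2}\Big(a_{0}\int_{0}^{t}\frac{2\mu}{\rho_{0}^{2}}-\mu-\frac{\kappa^{2}}{2a_{0}}+Va_{0}\Big)\zeta\,dt.
\]
If $R=\infty$, this vanishes for every $\zeta$. If $R<\infty$, it is nonnegative whenever $\int a_{0}\zeta\leq0$. So there is a constant $p_{0}\geq0$, equal to zero if $R=\infty$, such that the expression in parentheses equals $-p_{0}a_{0}$. Set
\[
p(t):=p_{0}+\int_{0}^{t}\frac{2\mu}{\rho_{0}^{2}}\geq0,\qquad y:=\frac{s}{\rho_{0}}.
\]
Since $k_{0}=(y^{2}a_{0})^{-1}$, the Euler-Lagrange equation becomes
\begin{equation}
\frac{\kappa^{2}}{a_{0}^{2}}+\Big(\frac{1}{y^{2}a_{0}^{2}}-y^{2}\Big)_{+}=2(V+p).\label{eq:EL}
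\end{equation}
Solving for $a_{0}$,
\begin{equation}
a_{0}^{-2}=\min\Big\{\frac{2(V+p)}{\kappa^{2}},\ \frac{y^{2}\big(2(V+p)+y^{2}\big)}{1+\kappa^{2}y^{2}}\Big\}.\label{eq:solved}
\end{equation}
Thus $a_{0}$ has a continuous positive representative on $(0,2)$, and $\rho_{0}$ and $p$ are of class $C^{1}$.

Now consider the $C^{1}$ functions
\[
\hat{a}:=\frac{\kappa}{\sqrt{2(V+p)}},\qquad N:=\rho_{0}^{2}-s^{2}\hat{a}.
\]
By (\ref{eq:EL}) we have $a_{0}\geq\hat{a}$, with equality where $k_{0}\leq1$. Since $\rho_{0}^{2}=s^{2}a_{0}k_{0}$, it follows that $N$ has the same sign as $k_{0}-1$. At any point where $N\leq0$ we therefore have $a_{0}=\hat{a}$ and $p'=0$, and so
\begin{align}
N' & =-2\hat{a}-(2-2t)\hat{a}+\frac{t(2-t)\,\hat{a}\,V'}{2(V+p)}\nonumber \\
 & =-\frac{(2-t)\,\hat{a}}{2(V+p)}\big(4V-tV'+4p\big)\leq0.\label{eq:Nprime}
\end{align}
Suppose $N(t_{1})<0$. By (\ref{eq:Nprime}), $N\leq N(t_{1})$ on all of $[t_{1},2)$. On this interval $t(2-t)a_{0}=\rho_{0}^{2}-N\geq|N(t_{1})|$, so $a_{0}$ is not integrable near $t=2$. This contradicts $\rho_{0}(t_{1})<\infty$. Hence $N\geq0$, that is, $k_{0}\geq1$.

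The minimum in (\ref{eq:solved}) is then given by the second entry, so $a_{0}\in C^{1}$. Finally, at a zero of $N\geq0$ we must have $N'=0$. By (\ref{eq:Nprime}) this is impossible if $tV'<4V$.
\end{proof}

The function $\rho_{0}$ is a decreasing $C^{2}$ diffeomorphism from $(0,2)$ onto $(0,R_{0})$. We define \textbf{the hedgehog} $h$ by
\[
1-\cos f(r)=\rho_{0}^{-1}(r)\ \text{ for }r<R_{0},\qquad f(r)=0\ \text{ for }r\geq R_{0}.
\]
With $q:=-f'$ and $y=\sin f/r$, we have at $r=\rho_{0}(t)$
\begin{equation}
qy=a_{0}^{-1},\qquad q/y=k_{0},\qquad r\,dr=-a_{0}\,dt.\label{eq:qy}
\end{equation}
For this map $|\nabla h|^{2}=q^{2}+y^{2}$ and $b=qy$. So $\int b\,dx=4\pi$, and since $k_{0}\geq1$,
\begin{equation}
E(h)=2\pi\int_{0}^{2}\Big(\frac{k_{0}+k_{0}^{-1}}{2}+\frac{\kappa^{2}}{2a_{0}}+Va_{0}\Big)dt=2\pi\mathcal{F}(a_{0}).\label{eq:Eh}
\end{equation}
The map $h$ is continuous, and it is $C^{2}$ away from the origin and the circle $|x|=R_{0}$, with square integrable gradient. Hence $h\in\mathcal{M}_{R}$.

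Proposition \ref{prop:rearr} and (\ref{eq:Eh}) already give (\ref{eq:main}). To keep the remainders, we write for $m\in\mathcal{M}_{R}$
\[
\delta:=E(m)-E(h),\qquad\alpha:=\sqrt{a/a_{0}},\qquad\beta:=\sqrt{k/k_{0}},\qquad\sigma:=\sqrt{k_{a}/k}\in(0,1].
\]

\begin{lem}
\label{lem:quant}We have
\begin{equation}
\delta\geq\mathcal{R}(m)+2\pi\int_{0}^{2}\Big(\Theta+\frac{\kappa^{2}}{2a_{0}}(\alpha^{-1}-1)^{2}+Va_{0}(\alpha-1)^{2}\Big)dt,\label{eq:quant}
\end{equation}
with a function $\Theta$ that satisfies
\begin{equation}
\Theta\geq\frac{k_{0}}{2}(\beta-1)^{2}+\frac{(\beta^{-1}-1)^{2}}{2k_{0}}\qquad\text{and}\qquad\Theta\geq\frac{(1-k_{0}^{-1})^{2}}{18}(1-\sigma).\label{eq:Theta}
\end{equation}
\end{lem}

\begin{proof}
Since $a_{0}$ is the minimizer, $\delta\geq E(m)+E(h)-4\pi\mathcal{F}(\sqrt{aa_{0}})$. Put $K:=\sqrt{kk_{0}}=\beta k_{0}$. By (\ref{eq:geom}) we have $k_{\sqrt{aa_{0}}}\leq K\sigma$. Inserting (\ref{eq:identity}) and (\ref{eq:Eh}), we obtain (\ref{eq:quant}) with
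\begin{align*}
\Theta & :=\frac{k+k^{-1}}{2}+\frac{k_{0}+k_{0}^{-1}}{2}-2\Psi(K\sigma)\\
 & \phantom{:}=\frac{k_{0}}{2}(\beta-1)^{2}+\frac{(\beta^{-1}-1)^{2}}{2k_{0}}+\big[K+K^{-1}-2\Psi(K\sigma)\big].
\end{align*}
The bracket is nonnegative, which is the first bound in (\ref{eq:Theta}).

For the second, let $\nu:=1-k_{0}^{-1}\in[0,1)$. If $K\leq k_{0}^{2/3}$, then $1-\beta\geq1-k_{0}^{-1/3}\geq\nu/3$, and the first term of $\Theta$ is at least $\nu^{2}/18$. If $K>k_{0}^{2/3}$, the bracket equals
\[
2\int_{\log(K\sigma)}^{\log K}\sinh(x_{+})\,dx\geq2\sinh\Big(\frac{\log k_{0}}{3}\Big)\min\Big\{\frac{\log k_{0}}{3},\,\log\frac{1}{\sigma}\Big\}\geq\frac{2\nu^{2}}{9}(1-\sigma),
\]
where we used $\log k_{0}\geq\nu$ and $\log(1/\sigma)\geq1-\sigma$.
\end{proof}

By (\ref{eq:chain}) we have $\sigma^{-2}\geq1+c_{0}\mathcal{A}(\Omega_{t})^{2}$. So Lemma \ref{lem:quant} has the following consequence, which is the analog of \cite[Corollary 4.3]{GJM}.

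\begin{cor}
\label{cor:goal}There is a universal constant $c>0$ such that for all $m\in\mathcal{M}_{R}$
\[
E(m)\geq E(h)+c\int_{0}^{2}\big(1-k_{0}(t)^{-1}\big)^{2}\mathcal{A}(\Omega_{t})^{2}\,dt.
\]
\end{cor}

\section{The Case of Equality}

\noindent The hedgehog is a $C^{2}$ diffeomorphism from $\{0<|z|<R_{0}\}$ onto $\mathbb{S}^{2}\setminus\{\pm e_{3}\}$. Let $T$ be its inverse. On $\{0<u<2\}$ we define the $2\times2$ matrix
\[
M:=DT(m)\nabla m.
\]
The remainders in Lemma \ref{lem:quant} say that $M$ is nearly a rotation. Below, $C$ denotes constants that may depend on $\kappa$, $V$, $R$ and the interval $I$, but not on $m$.

\begin{lem}
\label{lem:rigid}For every compact interval $I\subset(0,2)$ and every $m\in\mathcal{M}_{R}$,
\begin{equation}
\mathcal{R}(m)+\int_{I}\big((\alpha-\alpha^{-1})^{2}+(\beta-\beta^{-1})^{2}\big)dt\leq C\delta\label{eq:ab}
\end{equation}
and
\begin{equation}
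\int_{\{u\in I\}}\dist(M,SO(2))^{2}\,dx\leq C\delta.\label{eq:SO2}
\end{equation}
\end{lem}

\begin{proof}
On $I$ the functions $a_{0}$, $k_{0}$ and $V$ lie between positive constants, so (\ref{eq:ab}) follows from Lemma \ref{lem:quant}.

We have $T(m)=\rho_{0}(u)\,e$ with the unit vector $e:=(m_{1},m_{2})/s(u)$. Since $\rho_{0}'=-a_{0}/\rho_{0}$ and $\rho_{0}^{2}=s^{2}a_{0}k_{0}$,
\[
M=e\otimes X_{1}+e^{\perp}\otimes X_{2}^{\perp},\qquad X_{1}:=\rho_{0}'(u)\nabla u=-\sqrt{\frac{a_{0}}{k_{0}}}\,\xi,\qquad X_{2}:=-\sqrt{a_{0}k_{0}}\,\eta.
\]
The rotations are the matrices $e\otimes n+e^{\perp}\otimes n^{\perp}$ with $|n|=1$. So with $W:=\frac{1}{2}(X_{1}+X_{2})$,
\[
\dist(M,SO(2))^{2}=\tfrac{1}{2}|X_{1}-X_{2}|^{2}+2(|W|-1)^{2}.
\]
From $|W|^{2}=a_{0}b+\frac{1}{4}|X_{1}-X_{2}|^{2}$ we get $||W|-1|\leq|a_{0}b-1|+\frac{1}{2}|X_{1}-X_{2}|$. Hence
\[
\dist(M,SO(2))^{2}\leq2|X_{1}-X_{2}|^{2}+4(a_{0}b-1)^{2}.
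\]
By Lemma \ref{lem:stokes} and (\ref{eq:squares}),
\begin{align*}
\langle|X_{1}-X_{2}|^{2}\rangle_{t} & =a_{0}k_{0}\langle|\eta-\xi/k|^{2}\rangle_{t}+a_{0}(\beta-\beta^{-1})^{2},\\
\langle(a_{0}b-1)^{2}\rangle_{t} & =a_{0}^{2}\langle(b-1/a)^{2}\rangle_{t}+a_{0}(\alpha-\alpha^{-1})^{2}.
\end{align*}
So (\ref{eq:coarea}) and (\ref{eq:ab}) bound the integral over $\{u\in I\}\cap G$. On $\{u\in I\}\setminus G$ the integrand is at most $C(|\nabla m|^{2}+V(u))$, and this part is bounded by $C\mathcal{R}(m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The inequality is Corollary \ref{cor:goal}, and rigid motions preserve $E$ and $\mathcal{M}_{R}$. Suppose $\delta=0$. By Lemma \ref{lem:rigid}, $M\in SO(2)$ almost everywhere on $O:=\{0<u<2\}$. In particular $|\rho_{0}'(u)\nabla u|=1$ there. So for each small $\varepsilon>0$ the truncation of $u$ to $[\varepsilon,2-\varepsilon]$ is Lipschitz. It follows that $u$ is continuous and $O$ is open.

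On $O$ the map $T(m)$ belongs to $H_{\mathrm{loc}}^{1}$ and has gradient $M$. It is therefore holomorphic, with derivative of modulus one. On a component $O_{1}$ of $O$ it is thus a rigid motion $g$, and $m=h\circ g$ there. By continuity of $u$, the open set $O_{1}$ is relatively closed in the connected set $\{0<|g|<R_{0}\}$, so the two sets coincide.

Each component contributes $4\pi$ to $\int b\,dx$, and $b=0$ almost everywhere outside $O$. Hence there is exactly one component. If $R_{0}<\infty$, then on the connected set $\{|g|\geq R_{0}\}$ the continuous function $u$ takes values in $\{0,2\}$ and vanishes on the boundary, so it is zero. Thus $m=h\circ g$.
\end{proof}

\part{The Quantitative Version}

\noindent Here we prove Theorem \ref{thm:stab}. From now on $R=\infty$ and $tV'<4V$, so $k_{0}>1$ by Lemma \ref{lem:compare}.

\section{The Level Sets}

\noindent Corollary \ref{cor:goal} controls the asymmetry only on average over the levels. Passing to a given level by inclusion, as in \cite[Appendix B]{GJM}, would cost a power of the asymmetry. Instead we start from one good level and move outward along rays, using (\ref{eq:SO2}).

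\begin{prop}
\label{prop:disks}Let $I=[t_{-},t_{+}]\subset(0,2)$. If $m\in\mathcal{M}$ and $\delta$ is small enough, depending on $\kappa$, $V$ and $I$, then there is $x_{0}\in\mathbb{R}^{2}$ such that
\[
|\Omega_{t}\triangle(x_{0}+D_{\rho_{0}(t)})|\leq C\sqrt{\delta}\qquad\text{for all }t\in I.
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:quant} and (\ref{eq:ab}) on $J:=[t_{-},1+t_{+}/2]$. We find $t_{1}\in J\setminus I$ at which (\ref{eq:chain}) holds and
\[
(\alpha-\alpha^{-1})^{2}+(\beta-\beta^{-1})^{2}+(1-\sigma)\leq C\delta.
\]
Let $r_{1}:=\rho_{0}(t_{1})$, which lies in a fixed compact subset of $(0,\infty)$. At $t_{1}$ the two ends of (\ref{eq:chain}) are $\pi r_{1}^{2}\alpha^{2}\beta^{2}\sigma^{2}$ and $\pi r_{1}^{2}\alpha^{2}\beta^{2}$. Hence $|\Omega_{t_{1}}|=\pi r_{1}^{2}+O(\sqrt{\delta})$ and $\mathcal{A}(\Omega_{t_{1}})^{2}\leq C\delta$. After a translation,
\begin{equation}
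|\Omega_{t_{1}}\triangle D_{r_{1}}|\leq C\sqrt{\delta}.\label{eq:good}
\end{equation}

Let $t\in I$ and $S:=\Omega_{t}\setminus\Omega_{t_{1}}$. We have $|S\cap G|=2\pi\int_{t}^{t_{1}}a_{0}\alpha^{2}$ and $|S\setminus G|\leq C\mathcal{R}(m)$. By (\ref{eq:ab}), $\int_{J}|\alpha^{2}-1|\leq C\sqrt{\delta}$, and therefore
\begin{equation}
|\Omega_{t}|=\pi\rho_{0}(t)^{2}+O(\sqrt{\delta}).\label{eq:area}
\end{equation}

Consider the bounded $H_{\mathrm{loc}}^{1}$ function
\[
v:=\rho_{0}\big(\max\{t,\min\{u,t_{1}\}\}\big)-r_{1}\geq0.
\]
It vanishes on $\Omega_{t_{1}}$ and equals $\rho_{0}(t)-r_{1}$ outside $\Omega_{t}$. Moreover
\[
|\nabla v|\leq|X_{1}|\mathbf{1}_{S}\leq\mathbf{1}_{S}+d,\qquad d:=\dist(M,SO(2))\,\mathbf{1}_{S},
\]
and $\|d\|_{L^{1}}\leq C\sqrt{\delta}$ by (\ref{eq:SO2}) and (\ref{eq:area}). With (\ref{eq:good}) this gives $\|v\|_{W^{1,1}(D_{r_{1}})}\leq C\sqrt{\delta}$. By the trace inequality, the function
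\[
\epsilon(\vartheta):=v(r_{1}e^{i\vartheta})+\int_{r_{1}}^{\infty}d(re^{i\vartheta})\,dr
\]
satisfies $\int_{0}^{2\pi}\epsilon\,d\vartheta\leq C\sqrt{\delta}$. Along almost every ray, $v(re^{i\vartheta})\leq r-r_{1}+\epsilon(\vartheta)$ for $r\geq r_{1}$. So almost every point outside $\Omega_{t}\cup D_{r_{1}}$ has $r\geq\rho_{0}(t)-\epsilon(\vartheta)$. Using (\ref{eq:good}) once more, we get $|D_{\rho_{0}(t)}\setminus\Omega_{t}|\leq C\sqrt{\delta}$. The proposition now follows from (\ref{eq:area}).
\end{proof}

Proposition \ref{prop:disks} gives (\ref{eq:asym}) when $\delta$ is small. For the other values of $\delta$, it holds because $\mathcal{A}\leq1$.

\section{The Energy Norm}

\noindent We assume in addition that $V\in C^{2}([0,2])$ and $V'(0)>0$, and we prove (\ref{eq:H1}). The argument combines compactness with linearization, in the manner of Bianchi and Egnell \cite{BE}. The nondegeneracy that it requires comes from (\ref{eq:SO2}).

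We write $u_{h}$ and $b_{h}$ for the functions $u$ and $b$ of the hedgehog. Lemma \ref{lem:reg} in the appendix shows that $R_{0}=\infty$ and bounds the derivatives of $h$. Since
\begin{equation}
|m-e_{3}|^{2}=2u\leq CV(u)+4\cdot\mathbf{1}_{\Omega_{1}},\label{eq:dom}
\end{equation}
every $m\in\mathcal{M}$ has $m-e_{3}\in H^{1}(\mathbb{R}^{2})$.

We use the following localization twice. Given a compact annulus $\mathcal{K}\subset\mathbb{R}^{2}\setminus\{0\}$, choose a compact interval $I\subset(0,2)$ containing $u_{h}(\mathcal{K})$ in its interior. Choose $\tilde{T}\in C^{2}(\mathbb{R}^{3};\mathbb{R}^{2})$ that agrees with $T$ on a neighborhood in $\mathbb{S}^{2}$ of $\{n:1-n_{3}\in I\}$. Then the gradient of $\tilde{T}(m)$ equals $M$ almost everywhere on $\{u\in I\}$.

\begin{lem}
\label{lem:compact}Let $m_{n}\in\mathcal{M}$ and $\delta_{n}:=E(m_{n})-E(h)\rightarrow0$. After rigid motions, $m_{n}-h\rightarrow0$ in $H^{1}$ along a subsequence.
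\end{lem}

\begin{proof}
By Proposition \ref{prop:disks} we can translate so that $\{u_{n}>1\}\rightarrow D_{\rho_{0}(1)}$ in measure. For any interval containing $1$, the centers in that proposition then tend to zero. So $\{u_{n}>t\}\rightarrow D_{\rho_{0}(t)}$ in measure for every $t\in(0,2)$. A subsequence of $m_{n}$ converges, weakly in $H_{\mathrm{loc}}^{1}$ and almost everywhere, to a map $m$ with $u=u_{h}$.

On $\mathcal{K}$ we have $\tilde{T}(m_{n})\rightharpoonup T(m)$ in $H^{1}$ and $\mathbf{1}_{\{u_{n}\in I\}}\rightarrow1$ almost everywhere. By (\ref{eq:SO2}), $\mathbf{1}_{\{u_{n}\in I\}}\partial_{\bar{z}}\big(\tilde{T}(m_{n})\big)\rightarrow0$ in $L^{2}$. So $T(m)$ is holomorphic on $\mathbb{C}\setminus\{0\}$. Its modulus is $|z|$, so it is a rotation, and we may assume $m=h$.

By (\ref{eq:quant}), $a_{n}^{-1/2}\rightarrow a_{0}^{-1/2}$ in $L^{2}(0,2)$. So (\ref{eq:squares}) gives $\liminf\int b_{n}^{2}\geq2\pi\int a_{0}^{-1}=\int b_{h}^{2}$. The other two terms of $E$ are lower semicontinuous. Since $E(m_{n})\rightarrow E(h)$, each of the three terms converges. Hence $\nabla m_{n}\rightarrow\nabla h$ in $L^{2}$ and $V(u_{n})\rightarrow V(u_{h})$ in $L^{1}$. The right-hand side of (\ref{eq:dom}) then converges in $L^{1}$, and the generalized dominated convergence theorem gives $m_{n}-h\rightarrow0$ in $L^{2}$.
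\end{proof}

In the next lemma and its proof, $\omega$ denotes bounded nonnegative functions, independent of $m$, that tend to zero at infinity.

\begin{lem}
\label{lem:garding}There is $c>0$ such that, if $m\in\mathcal{M}$ and $\phi:=m-h$ has $\|\phi\|_{H^{1}}\leq1$, then
\[
\delta\geq c\|\phi\|_{H^{1}}^{2}-\int\omega|\phi|^{2}dx-C\|\phi\|_{H^{1}}^{3}.
\]
\end{lem}

\begin{proof}
Write $b=b_{h}+B_{1}+B_{2}+B_{3}$, with $B_{j}$ homogeneous of degree $j$ in $\phi$. Then $b^{2}\geq b_{h}^{2}+2b_{h}(B_{1}+B_{2}+B_{3})$. Since $u-u_{h}=(h-e_{3})\cdot\phi+\frac{1}{2}|\phi|^{2}$, Taylor's formula gives
\[
V(u)-V(u_{h})\geq V'(u_{h})(h-e_{3})\cdot\phi+\tfrac{1}{2}V'(0)|\phi|^{2}-\omega|\phi|^{2}-C|\phi|^{4}.
\]
Using $\|\phi\|_{L^{4}}\leq C\|\phi\|_{H^{1}}$, we obtain
\[
\delta\geq L(\phi)+\frac{1}{2}\int\big(|\nabla\phi|^{2}+V'(0)|\phi|^{2}\big)+\kappa^{2}\int b_{h}(B_{2}+B_{3})-\int\omega|\phi|^{2}-C\|\phi\|_{H^{1}}^{4},
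\]
where $L(\phi):=\int\big(\nabla h\cdot\nabla\phi+\kappa^{2}b_{h}B_{1}+V'(u_{h})(h-e_{3})\cdot\phi\big)$.

By Lemma \ref{lem:reg} we may integrate by parts and write $L(\phi)=\int H\cdot\phi$, with $H\in L^{2}$ and $|H|\leq\omega$. Comparing the minimizer $h$ with $(h+\varepsilon\psi)/|h+\varepsilon\psi|$ for $\psi\in C_{c}^{\infty}$ shows that $H$ is parallel to $h$. Since $h\cdot\phi=-\frac{1}{2}|\phi|^{2}$, we get $|L(\phi)|\leq\int\omega|\phi|^{2}$.

Two of the three terms of $B_{2}$ are bounded by $|\nabla h||\phi||\nabla\phi|$. The third is $-h\cdot(\partial_{1}\phi\times\partial_{2}\phi)$, and
\[
2\,\partial_{1}\phi\times\partial_{2}\phi=\partial_{1}(\phi\times\partial_{2}\phi)+\partial_{2}(\partial_{1}\phi\times\phi).
\]
Integrating by parts against $b_{h}h$, we find
\[
\kappa^{2}\Big|\int b_{h}B_{2}\Big|\leq\int\omega|\phi||\nabla\phi|\leq\frac{1}{4}\int|\nabla\phi|^{2}+\int\omega^{2}|\phi|^{2}.
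\]
Finally we use Wente's inequality \cite[Appendix]{BC}: for $\phi,\psi\in H^{1}(\mathbb{R}^{2};\mathbb{R}^{3})$ with $\psi$ bounded,
\[
\Big|\int\psi\cdot(\partial_{1}\phi\times\partial_{2}\phi)\Big|\leq C\|\nabla\psi\|_{L^{2}}\|\nabla\phi\|_{L^{2}}^{2}.
\]
With $\psi=b_{h}\phi$ it gives $|\int b_{h}B_{3}|\leq C\|\phi\|_{H^{1}}^{3}$.
\end{proof}

\begin{proof}[Proof of (\ref{eq:H1})]
Since $\|\nabla(m-h)\|_{L^{2}}^{2}\leq8E(h)+4\delta$, only small $\delta$ matter. If (\ref{eq:H1}) fails, there are $m_{n}\in\mathcal{M}$ with
\[
\delta_{n}\rightarrow0,\qquad\varepsilon_{n}:=\inf_{g}\|m_{n}-h\circ g\|_{H^{1}}>0,\qquad\delta_{n}/\varepsilon_{n}^{2}\rightarrow0.
\]
By Lemma \ref{lem:compact} we may assume $\varepsilon_{n}\rightarrow0$. Distant translates of $h$ are not close to $h$, so the infimum is attained for large $n$. We may assume it is attained at the identity. Along a subsequence, $\psi_{n}:=(m_{n}-h)/\varepsilon_{n}$ converges weakly in $H^{1}$ to some $\psi$. Then $\psi\cdot h=0$, and $\psi$ is $H^{1}$-orthogonal to
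\begin{equation}
\partial_{1}h,\qquad\partial_{2}h,\qquad\partial_{\vartheta}h=e_{3}\times h.\label{eq:modes}
\end{equation}

On $\mathcal{K}$ write $\tilde{T}(m_{n}(x))=x+\varepsilon_{n}Y_{n}(x)$. Because $\tilde{T}\in C^{2}$ and $\nabla h$ is bounded, $Y_{n}$ is bounded in $H^{1}(\mathcal{K})$, and it converges weakly to $Y:=DT(h)\psi$. Let $\mathcal{K}_{n}$ be the part of $\mathcal{K}$ where $u_{n}\in I$ and $|\nabla Y_{n}|\leq\varepsilon_{n}^{-1/4}$. Then $|\mathcal{K}\setminus\mathcal{K}_{n}|\rightarrow0$. On $\mathcal{K}_{n}$, expanding the distance to $SO(2)$ at the identity gives
\[
|\sym\nabla Y_{n}|\leq\varepsilon_{n}^{-1}\dist(M_{n},SO(2))+C\varepsilon_{n}^{1/2}.
\]
By (\ref{eq:SO2}), the norm of the right-hand side in $L^{2}(\mathcal{K}_{n})$ tends to zero. So $\sym\nabla Y=0$ on every annulus, and $Y$ is an infinitesimal rigid motion of the plane. Thus $\psi=(\nabla h)Y$ is a linear combination of the fields (\ref{eq:modes}), and so $\psi=0$.

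By Rellich's theorem $\int\omega|\psi_{n}|^{2}\rightarrow0$. Lemma \ref{lem:garding} now gives $\liminf\delta_{n}/\varepsilon_{n}^{2}\geq c>0$, a contradiction. This completes the proof of Theorem \ref{thm:stab}.
\end{proof}

\appendix

\section{Regularity of the Hedgehog}

\noindent The equation (\ref{eq:EL}) is singular at both ends of the interval. The bound $k_{0}\geq1$ controls the profile there.

\begin{lem}
\label{lem:reg}Let $R=\infty$, $tV'<4V$, $V\in C^{2}([0,2])$ and $V'(0)>0$. Then $R_{0}=\infty$, $h-e_{3}\in H^{2}\cap W^{2,\infty}(\mathbb{R}^{2})$, and $\nabla h$ and $\nabla^{2}h$ tend to zero at infinity.
\end{lem}

\begin{proof}
We regard $q$, $y$ and $p$ as functions of $r\in(0,R_{0})$. By (\ref{eq:qy}) and Lemma \ref{lem:compare}, $q>y>0$. The equation (\ref{eq:EL}) becomes
\begin{equation}
Q:=(q^{2}-y^{2})(1+\kappa^{2}y^{2})=2V(u_{h})+2p-\kappa^{2}y^{4},\label{eq:Q}
\end{equation}
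and we have
\begin{equation}
p'=-\frac{q^{2}-y^{2}}{r},\qquad y'=-\frac{q\cos f+y}{r},\qquad u_{h}'=-q\sin f.\label{eq:derivs}
\end{equation}
Differentiating $h$ twice gives
\begin{equation}
|\nabla^{2}h|\leq C\big(|q'|+|y'|+q^{2}\big).\label{eq:hess}
\end{equation}

First let $r\rightarrow0$. The function $r\tan(f/2)$ has derivative $(1-k_{0})\tan(f/2)\leq0$. So $y=u_{h}/(r\tan(f/2))$ has a finite limit $y_{0}$. Since $p$ is monotone, (\ref{eq:Q}) shows that $q$ has a limit in $[0,\infty]$. By l'H\^opital's rule applied to $y=\sin f/r$, this limit is $y_{0}$. So $Q\rightarrow0$. As $p$ is positive and decreasing in $r$, (\ref{eq:Q}) also gives $y_{0}>0$.

Now $\sin f=O(r)$ and $1+\cos f=O(r^{2})$, so
\[
y'=\frac{q-y}{r}+O(r)\geq-Cr.
\]
Differentiating the right-hand side of (\ref{eq:Q}) gives $Q'\leq Cr$. Hence $Q$ and $q-y$ are $O(r^{2})$. Then $y'$, $p'$, $Q'$ and $q'$ are $O(r)$. By (\ref{eq:hess}), $h$ is of class $W^{2,\infty}$ near the origin.

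Next let $r\rightarrow R_{0}$. Then $f$, $y$ and $p$ tend to zero, and by (\ref{eq:Q}) so does $q$. Differentiating (\ref{eq:Q}) and using (\ref{eq:derivs}),
\[
(1+\kappa^{2}y^{2})\,qq'=(1-\kappa^{2}q^{2})\,yy'-V'(u_{h})\,q\sin f-\frac{q^{2}-y^{2}}{r}.
\]
Since $y\leq q$ and $|y'|\leq2q/r$, this gives $|f''|\leq C(f+|f'|)$ near $R_{0}$. If $R_{0}$ were finite, Gr\"onwall's inequality would force $f$ to vanish to the left of $R_{0}$, which is false. So $R_{0}=\infty$. For large $r$, (\ref{eq:hess}) gives $|\nabla h|+|\nabla^{2}h|\leq C(f+q)$. The right-hand side tends to zero, and it is square integrable by (\ref{eq:dom}) and $E(h)<\infty$.
\end{proof}

\end{document}
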